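\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\LL}{\mathcal L}
\newcommand{\C}{\mathcal C}
\newcommand{\W}{W^{1,\mathbf p}}
\newcommand{\Wo}{W^{1,\mathbf p}_o}
\newcommand{\e}{\varepsilon}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\dive}{\operatorname{div}}

\title{Wiener's criterion for anisotropic diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We characterize the regular boundary points of an arbitrary bounded open set for the anisotropic $p$-Laplacian, and the regular lateral points for the associated diffusion equation, by the divergence of a single Wiener integral. The result holds when the harmonic mean $\bar p$ of the exponents is less than $N$ and $\max p_i<(N-1)\bar p/(N-\bar p)$. It comes with a boundary modulus of continuity and with two-sided pointwise potential estimates. The criterion is necessary for all measurable coefficients and sufficient for continuous ones. For measurable coefficients it is not sufficient, unless all the exponents coincide. As an application, even an annulus can have irregular boundary points.
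\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

In a fibrous or layered medium, the flux may depend on the gradient through a different power law along each axis. The standard model for such a process is
\begin{equation}\label{eq}
\partial_tu-\LL u=0\quad\text{in }\Omega_T=\Omega\times(0,T],\qquad
\LL u=\sum_{i=1}^N\partial_i\big(a_i(x)|\partial_iu|^{p_i-2}\partial_iu\big),
\end{equation}
where $\Omega\subset\R^N$ is open and bounded. We ask at which points of $\partial\Omega$ the solutions of \eqref{eq}, and of its stationary version, take their boundary values continuously. Theorem \ref{main} gives a necessary and sufficient condition, in terms of a capacity that involves all the exponents at once.

\subsection{Origins of the Problem}
The operator $\LL$ and the double-phase operator are two basic examples of $(p,q)$-growth. For widely spread exponents, solutions of $\LL u=0$ can be unbounded \cite{Gia}. When the coefficients are constant, bounded solutions are locally Lipschitz if all $p_i\ge2$ \cite{BB}, and an intrinsic Harnack inequality holds if $2<p_i<\bar p(1+1/N)$ \cite{CMV}. Rough coefficients have been treated under restrictions on the gap between the exponents \cite{DGV,BK}. For equations with a point source, existence and upper bounds are proved in \cite{CV}. All these results concern the interior of the domain.

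\subsection{Wiener-type Criteria}
Suppose that all the exponents equal $p<N$. Then $x_o\in\partial\Omega$ is regular exactly when
\begin{equation}\label{classical}
\int_0^1\bigg(\frac{\operatorname{cap}_p(\overline{B_\rho(x_o)}\setminus\Omega)}{\rho^{N-p}}\bigg)^{\frac1{p-1}}\frac{d\rho}\rho=\infty .
\end{equation}
For $p=2$ this is due to Wiener \cite{Wie}, and to Littman, Stampacchia and Weinberger \cite{LSW} for measurable coefficients. For general $p$, sufficiency was proved by Maz'ya \cite{Maz} and by Gariepy and Ziemer \cite{GZ}. Kilpel\"ainen and Mal\'y \cite{KM} proved necessity, by means of two-sided estimates with the Wolff potential. The same test governs the lateral boundary for the parabolic $p$-Laplacian \cite{KL,BBGP,GLL}. Recently Avelin and Parviainen \cite{AP} found a criterion for that equation in arbitrary space-time domains.

Our starting point is the work of Ciani, Henriques and Skrypnik \cite{CHS}, who proved a sufficient condition of Wiener type for parabolic double-phase equations. There, the value of the phase at the boundary point selects one of two exponents, and the test is \eqref{classical} with that exponent. The authors raise the question of a capacity adapted to an energy with competing growths. We study this question for $\LL$, where no exponent can be discarded at any point or scale. We know of no earlier Wiener criterion, and no lower potential estimate, for $\LL$ with unequal exponents.

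\subsection{Setting}
Let $N\ge2$ and $1<p_1\le\dots\le p_N=:q$. The coefficients $a_i$ are measurable on $\R^N$, with $\Lambda^{-1}\le a_i\le\Lambda$. We put $S=\sum_i1/p_i$ and $\bar p=N/S$, and we assume
\begin{equation}\label{H}
\bar p<N,\qquad q<p_*:=\frac{(N-1)\bar p}{N-\bar p}=\frac{N-1}{S-1}.
\end{equation}
Equivalently, the two numbers
\[
\ell=q(S-1),\qquad \kappa=N-1-\ell
\]
are positive. For equal exponents they are $N-p$ and $p-1$. The range \eqref{H} is the one found in \cite{CV} for fundamental solutions when $\bar p<N$, and the exponents may lie on either side of $2$.

For a Lipschitz function $f$, monotone operator theory \cite{Lions} provides unique weak solutions of the problems
\begin{equation}\label{D}
\LL u=0\ \text{ in }\Omega,\qquad u-f\in\Wo(\Omega),
\end{equation}
\begin{equation}\label{CD}
\partial_tu=\LL u\ \text{ in }\Omega_T,\qquad (u-f)(\cdot,t)\in\Wo(\Omega)\ \text{ for a.e. }t,\qquad u(\cdot,0)=f(\cdot,0).
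\end{equation}
Both problems obey the comparison principle. A point $x_o\in\partial\Omega$ is \emph{regular} if, for every such $f$, the solution of \eqref{D} tends to $f(x_o)$ at $x_o$. Regularity of $(x_o,t_o)\in\partial\Omega\times(0,T]$ is defined in the same way through \eqref{CD}.

\subsection{Main Results and Applications}
Write $E(\xi)=\sum_i|\xi_i|^{p_i}$. The capacity of a compact set $K$ is
\[
\C(K)=\inf\Big\{\int_{\R^N}E(\nabla\phi)\,dx:\ \phi\text{ Lipschitz with compact support},\ \phi\ge1\text{ on }K\Big\}.
\]
For $k,\rho>0$, the intrinsic box centered at $x_o$ is
\begin{equation}\label{box}
Q(k,\rho)=\{x:\ |x_i-x_{o,i}|<r_i\ \text{ for all }i\},\qquad r_i=k\,(\rho/k)^{q/p_i}.
\end{equation}
If $\nu$ is a nonnegative increasing function of compact sets, we define, with $\sup\emptyset=0$,
\begin{equation}\label{delta}
\delta_\nu(\rho)=\sup\big\{k>0:\ \nu\big(\overline{Q(k,\rho)}\big)\ge k^\kappa\rho^\ell\big\}.
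\end{equation}
We write simply $\delta(\rho)$ when $\nu(K)=\C(K\setminus\Omega)$. Thus the capacity of the complement determines the shape of the box on which it is measured. For equal exponents the box is a cube, and $\delta(\rho)$ is the integrand of \eqref{classical} with cubes in place of balls.

The number $\e_o>0$ below depends only on $N$, the exponents and $\Lambda$. We say that the coefficients have \emph{small oscillation} in a set $U$ if $\osc_Ua_i\le\e_o$ for all $i$. This holds in a neighborhood of any point where they are continuous.

\begin{theorem}\label{main}
Assume \eqref{H}, and let $x_o\in\partial\Omega$ and $t_o\in(0,T]$. If the coefficients have small oscillation near $x_o$, the following are equivalent:
\begin{itemize}
\item[(i)] $x_o$ is regular for \eqref{D};
\item[(ii)] $(x_o,t_o)$ is regular for \eqref{CD};
\item[(iii)] $\displaystyle\int_0^1\delta(\rho)\,\frac{d\rho}\rho=\infty$.
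\end{itemize}
For arbitrary measurable coefficients, each of {\rm(i)} and {\rm(ii)} implies {\rm(iii)}.
\end{theorem}

Sufficiency is quantitative. Let $\beta=(q-1)/\kappa$. Then $\beta\ge1$, with equality only for equal exponents. Put $\Phi(t)=(1+(\beta-1)t)^{-1/(\beta-1)}$ if $\beta>1$, and $\Phi(t)=e^{-t}$ if $\beta=1$.

\begin{theorem}\label{modulus}
Assume \eqref{H}. Let $x_o\in\partial\Omega$, and let the coefficients have small oscillation in $Q=Q(1,R)$. Let $u\in\W(\Omega\cap Q)$ be a bounded solution of $\LL u=0$. Suppose that $f\in C(\R^N)\cap\W_{loc}(\R^N)$ and that $\eta(u-f)\in\Wo(\Omega)$ for all $\eta\in C_o^\infty(Q)$. Then, for $0<\rho<R$,
\[
\sup_{\Omega\cap Q(1,\rho)}|u-f(x_o)|\le\max_{\partial\Omega\cap\overline Q}|f-f(x_o)|+3\omega\,\Phi\bigg(\frac c\omega\int_\rho^R\delta(r)\frac{dr}r\bigg).
\]
Here $\omega=1+\sup|u|+\sup_Q|f|$, and $c>0$ depends only on $N$, the exponents and $\Lambda$.
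\end{theorem}

We also obtain the anisotropic form of the estimates of Kilpel\"ainen and Mal\'y.

\begin{theorem}\label{wolff}
Assume \eqref{H}. Let $u\in\Wo(\R^N)$ solve $-\LL u=\mu$, where $\mu$ is a nonnegative measure, and set $u(x_o)=\operatorname{ess\,liminf}_{x\to x_o}u(x)$. If the coefficients have small oscillation in $\R^N$, then at every point $x_o$
\[
\frac1C\int_0^\infty\delta_\mu(\rho)\frac{d\rho}\rho\le u(x_o)\le C\int_0^\infty\delta_\mu(\rho)\frac{d\rho}\rho ,
\]
where $C$ depends only on $N$, the exponents and $\Lambda$. The upper bound holds for arbitrary measurable coefficients.
\end{theorem}

A restriction on the coefficients is unavoidable, because the theorem of Littman, Stampacchia and Weinberger does not survive any amount of anisotropy.

\begin{theorem}\label{rough}
Let $\bar p<N$ and $p_1<p_N$. There are a bounded open set $\Omega$ with $0\in\partial\Omega$, and measurable coefficients bounded above and away from zero, such that the origin is irregular for \eqref{D} although $|Q(1,\rho)\setminus\Omega|\ge c\,|Q(1,\rho)|$ for all $\rho>0$. Under \eqref{H}, this set satisfies {\rm(iii)}.
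\end{theorem}

The criterion can be computed, and it shows that smoothness of the boundary does not imply regularity.

\begin{corollary}\label{cusp}
Let $p_1=p<q=p_2=\dots=p_N$ with $q<N-1$, and let the coefficients be continuous. Write $x=(x_1,y)$, and suppose that near the origin $\R^N\setminus\Omega=\{x_1\le-A|y|^\alpha\}$, with $A,\alpha>0$. Then the origin is regular if and only if $\alpha\ge q/p$. In particular, the exterior cone condition is never sufficient for these exponents. If moreover $q>2p$, the points $(\pm1,0)$ are irregular for the annulus $\{1<|x|<2\}$.
\end{corollary}

We do not characterize regular points when $q\ge p_*$, nor in the limiting case $\bar p=N$. For $q>p_*$ no positive lower bound as in Theorem \ref{wolff} is possible; see Remark \ref{range}. For $\bar p>N$ every point is regular for \eqref{D}, by Sobolev embedding.

Several ideas below are borrowed. The upper bound adapts the iteration of \cite{KM}. Implicit definitions like \eqref{delta} appear, for the parabolic $p$-Laplacian, in \cite{LSS,AP}. Adding up lower bounds along a selected chain of cylinders is the scheme of \cite{GLL,CHS,AP}. Positivity is spread by comparison with a special solution in \cite{CMV}, and reflections are applied to anisotropic equations in \cite{FVV}. The key step here is Proposition \ref{positivity}, which turns mass into a pointwise lower bound in the whole range \eqref{H}. It needs neither a Harnack inequality nor an explicit barrier.

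\subsection*{Structure of the paper}
Section \ref{s2} fixes the notation. Section \ref{s3} contains the local estimates, up to the expansion of positivity. Section \ref{s4} relates mass, capacity and positivity on intrinsic boxes. In Section \ref{s5} we prove Theorems \ref{main}--\ref{wolff} and Corollary \ref{cusp}. The Appendix proves Theorem \ref{rough}.

\section{Notation}\label{s2}
\begin{itemize}
\item \emph{Constants.} The data are $N$, $p_1,\dots,p_N$ and $\Lambda$. The letters $c,C$ denote positive constants that depend only on the data, unless we say otherwise.
\item \emph{Exponents.} We set $p^*=N/(S-1)$ and $\chi=S/(S-1)>1$. Then $p_*<p^*$ and $p^*-\chi=p_*-1$. A prime on an exponent denotes its H\"older conjugate.
\item \emph{Geometry.} We write $Q_r=(-r,r)^N$, and $tQ$ for the concentric dilate of a box $Q$ by the factor $t$. The box $Q(k,\rho)$ is increasing in $\rho$ and nonincreasing in $k$. Its volume is $2^Nk^{N-qS}\rho^{qS}$, and $Q(h,h)$ is a cube of half-side $h$.
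\item \emph{Functions.} Inequalities between measurable functions hold almost everywhere. Their suprema, infima, oscillations and limits are essential ones. We write $\A_i(x,\xi)=a_i(x)|\xi_i|^{p_i-2}\xi_i$ and omit the variable $x$.
\end{itemize}

\section{Preliminaries}\label{s3}

\subsection{Solutions and scaling}
For a bounded open set $D$, the space $\W(D)$ consists of the functions $u\in L^q(D)$ with $\partial_iu\in L^{p_i}(D)$. For any open $D$, the space $\Wo(D)$ is the completion of $C_o^\infty(D)$ in the norm $\sum_i\|\partial_iu\|_{p_i}$, and its elements are extended by zero. Troisi's inequality \cite{Tro}, namely $\|\phi\|_{p^*}\le C\prod_i\|\partial_i\phi\|_{p_i}^{1/N}$, gives
\begin{equation}\label{sob}
\int|\phi|^{p^*}dx\le C\Big(\int E(\nabla\phi)\,dx\Big)^{\chi},\qquad\phi\in\Wo(\R^N).
\end{equation}
The usual lattice properties hold, with the proofs in \cite[Ch.~1]{HKM}. In particular, let $D$ be bounded. Then $\Wo(D)$ contains the Lipschitz functions that vanish outside $D$. It also contains every $v\in\W(D)$ with $0\le v\le w$ for some $w\in\Wo(D)$.

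A function $u\in\W_{loc}(D)$ is a \emph{supersolution} if $\mu=-\LL u$ is a nonnegative distribution, and hence a measure. For compactly supported $\phi\in\Wo(D)$ we write $\langle\mu,\phi\rangle=\int\A(\nabla u)\cdot\nabla\phi\,dx$. This pairing preserves order and equals $\int\phi\,d\mu$ for Lipschitz $\phi$. If $D'\Subset D$, every measure $\nu$ with $0\le\nu\le\mu$ belongs to the dual of $\Wo(D')$.

The field $\A$ is strictly monotone. This gives the comparison principle in the following form:
\begin{equation}\label{comp}
\phi=(w-v)_+\in\Wo(D),\quad\int\big(\A(\nabla w)-\A(\nabla v)\big)\cdot\nabla\phi\,dx\le0\quad\Longrightarrow\quad w\le v\ \text{ in }D.
\end{equation}

The sides in \eqref{box} satisfy $(k/r_i)^{p_i}=(k/\rho)^q$ for all $i$, and $k^{-1}(k/\rho)^q\prod_ir_i=k^\kappa\rho^\ell$. Let $\Psi(z)=x_o+(r_1z_1,\dots,r_Nz_N)$, so that $\Psi(Q_1)=Q(k,\rho)$. If $-\LL u=\mu$, then
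\begin{equation}\label{scale}
\tilde u=\frac{u\circ\Psi}k\quad\text{solves}\quad-\tilde\LL\tilde u=\tilde\mu,\qquad\tilde\mu(B)=\frac{\mu(\Psi(B))}{k^\kappa\rho^\ell},
\end{equation}
where $\tilde\LL$ has the coefficients $a_i\circ\Psi$.

\subsection{Energy Estimates and Critical Mass Lemma}
We test with powers $\eta^q$ of cut-off functions $0\le\eta\le1$. Young's inequality is always combined with the fact that $(q-1)p_i'\ge q$. The next two lemmas are standard and use only $\bar p<N$.

\begin{lemma}\label{DG}
There is $\nu_o>0$, depending only on the data, with the following property. If $Q=Q(k,\rho)$, if $v\ge0$ is a supersolution in $2Q$, and if $|\{v<k\}\cap2Q|\le\nu_o|Q|$, then $v\ge k/2$ in $Q$.
\end{lemma}

\begin{proof}
By \eqref{scale} we may take $k=1$ and $Q=Q_1$. Let $t_j=\frac12+2^{-j-1}$ and $A_j=\{v<t_j\}\cap Q_{1+2^{-j}}$. Let $\eta_j$ be a cut-off function between $Q_{1+2^{-j-1}}$ and $Q_{1+2^{-j}}$. Testing with $\phi_j=(t_j-v)_+\eta_j^q$ gives $\int E(\nabla\phi_j)\le C2^{jq}|A_j|$. By \eqref{sob},
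\[
2^{-(j+2)p^*}|A_{j+1}|\le C\big(2^{jq}|A_j|\big)^\chi .
\]
Hence $|A_j|\to0$ if $|A_0|$ is small enough.
\end{proof}

\begin{lemma}\label{bounded}
If $G_+\in\Wo(D)$ and $-\LL G\le\theta\mathbf 1_B$ in $D$, with $|B|<\infty$, then $G\le C\theta^{1/(\bar p-1)}$. The constant depends only on the data and on $|B|$.
\end{lemma}

\begin{proof}
For $t\ge0$ put $w=(G-t)_+$ and $A(t)=|B\cap\{G>t\}|$. Testing with $w$ and using \eqref{sob}, we get $\|w\|_{p^*}^{\bar p-1}\le C\theta A(t)^{1-1/p^*}$. So for $t'>t$,
\[
(t'-t)^{p^*}A(t')\le C\theta^{\frac{p^*}{\bar p-1}}A(t)^{\frac{p^*-1}{\bar p-1}} .
\]
The last exponent exceeds $1$. By Stampacchia's iteration lemma, $A(t)=0$ for $t=C\theta^{1/(\bar p-1)}$, and then $w=0$.
\end{proof}

\subsection{Testing with negative powers}
Since $q<p_*$, we can fix $\tau\in(0,1)$ so small that
\[
s:=(1+\tau)(q-1)<s_1:=p^*-(1+\tau)\chi .
\]

\begin{lemma}\label{KMlemma}
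Let $u$ be a supersolution in a neighborhood of $\overline{Q_1}$, with measure $\mu$. Then
\[
\int_{Q_{1/2}}(u-1)_+^s\,dx\le CY^\chi,\qquad Y:=\mu(\overline{Q_1})+\int_{Q_1}u_+^s\,dx .
\]
\end{lemma}

\begin{proof}
Let $\eta$ be a cut-off function between $Q_{1/2}$ and $Q_1$. We test with $(2^\tau-\max\{u,\frac12\}^{-\tau})\eta^q$, which lies between $0$ and $2\eta^q$. This gives
\[
\int_{\{u>1/2\}}u^{-1-\tau}\eta^qE(\nabla u)\le C\mu(\overline{Q_1})+C\sum_i\int_{Q_1\cap\{u>1/2\}}\eta^{q-1}|\partial_iu|^{p_i-1}.
\]
The last integrand is at most $\e u^{-1-\tau}\eta^q|\partial_iu|^{p_i}+C_\e u^{(1+\tau)(p_i-1)}$. After absorbing the first term, we find that the left side is at most $CY$.

For $t\ge1$, let $\phi=\eta^q\min\{(u-t/2)_+,t/2\}$. Since $q-s\le1$,
\[
\int E(\nabla\phi)\le Ct^{1+\tau}Y+Ct^q|\{u>t/2\}\cap Q_1|\le Ct^{1+\tau}Y .
\]
By \eqref{sob}, $|\{u>t\}\cap Q_{1/2}|\le Ct^{-s_1}Y^\chi$. As $s<s_1$, integration in $t$ finishes the proof.
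\end{proof}

\subsection{Expansion of Positivity}
We first show that the potential of a unit mass cannot be small in measure.

\begin{lemma}\label{spread}
Let $\nu$ be a probability measure supported in $\overline{Q_1}$, and let $G\in\Wo(Q_2)$ solve $-\LL G=\nu$. Then $G\ge0$, and for all $t>0$
\begin{equation}\label{weak}
\int_{\{G\le t\}}E(\nabla G)\,dx\le\Lambda t,\qquad|\{G>t\}|\le Ct^{1-p_*}.
\end{equation}
Moreover $|\{G>c_1\}|\ge c_1$, where $c_1\in(0,1)$ depends only on the data.
\end{lemma}

\begin{proof}
Testing with $G_-$ and with $\min\{G,t\}$ gives $G\ge0$ and the first bound. The second follows from \eqref{sob} applied to $\min\{G,t\}$. Testing with a cut-off function equal to $1$ on $\overline{Q_1}$ gives
\[
1\le C\sum_i\int_{Q_2}|\partial_iG|^{p_i-1}dx.
\]
Let $\e>0$ and $m=|\{G>\e\}|$. Split $Q_2$ into $\{G\le\e\}$ and the sets $\{2^j\e<G\le2^{j+1}\e\}$, $j\ge0$. H\"older's inequality and \eqref{weak} yield
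\[
1\le C\sum_i\e^{1/p_i'}+C\sum_i\sum_{j\ge0}(2^j\e)^{1/p_i'}\min\big\{m,(2^j\e)^{1-p_*}\big\}^{1/p_i}.
\]
Fix $\e$ so that the first term is at most $\frac12$. The terms of the double series are dominated by $(2^j\e)^{1-p_*/p_i}$, which is summable by \eqref{H}. So the series tends to zero with $m$, and $m$ is bounded below in terms of the data.
\end{proof}

\begin{lemma}\label{expansion}
For every $R\ge1$ there are $L,c,\e>0$, depending only on the data and on $R$, with the following property. If $\osc_{Q_L}a_i\le\e$ for all $i$, if $v\ge0$ is a supersolution in $Q_L$, and if $v\ge1$ in $Q_1$, then $v\ge c$ in $Q_R$.
\end{lemma}

\begin{proof}
\emph{Step 1: a comparison function.} By Lemma \ref{bounded} we can fix $\theta>0$ so that, for every open set $D$, the solution $G\in\Wo(D)$ of $-\LL G=\theta\mathbf 1_{Q_1}$ satisfies $0\le G\le1$. Given $k\in(0,1)$, define $\rho$ by $k^\kappa\rho^\ell=2^N\theta$. The box $Q=Q(k,\rho)$ centered at the origin then has half-sides
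\[
r_i=(2^N\theta)^{q/(\ell p_i)}\,k^{1-p_*/p_i}.
\]
By \eqref{H}, all of them tend to infinity as $k\to0$. We shall take $k$ small, $D=2Q$, and $L$ so large that $D\Subset Q_L$. The function $(G-v)_+$ vanishes in $Q_1$, so \eqref{comp} gives $v\ge G$ in $D$.

\emph{Step 2: constant coefficients.} Choose constants $\bar a_i\in[\Lambda^{-1},\Lambda]$ with $|a_i-\bar a_i|\le\e$ in $D$. Let $\bar G$ be the function of Step 1 for these coefficients. By Lemma \ref{spread} and \eqref{scale},
\begin{equation}\label{big}
|\{\bar G>c_1k\}|\ge c_12^{-N}|Q| .
\end{equation}
Fix $i$ and $0<b<2r_i$. Let $x^b$ be the reflection of $x$ in the hyperplane $\{x_i=b\}$, and put $\bar G^b(x)=\bar G(x^b)$. For $x\in D^+=D\cap\{x_i>b\}$ we have $x^b\in D$ and $\mathbf 1_{Q_1}(x^b)\ge\mathbf 1_{Q_1}(x)$. Also $(\bar G-\bar G^b)_+\in\Wo(D^+)$, as one sees by approximating $\bar G$ with nonnegative test functions. The operator commutes with the reflection, so \eqref{comp} gives $\bar G\le\bar G^b$ in $D^+$. The symmetric statement holds for $b<0$. Changing one coordinate at a time, we obtain
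\[
\bar G(x')\ge\bar G(x)\quad\text{for a.e. pair }(x,x')\in D\times D\text{ with }|x_i'|\le|x_i|\text{ for all }i .
\]
Choose $c_2>0$, depending only on the data, so that the points of $D$ with $|x_i|<c_2r_i$ for some $i$ have measure less than $c_12^{-N}|Q|$. By \eqref{big}, we have $\bar G>c_1k$ on a set of positive measure where $|x_i|\ge c_2r_i$ for all $i$. Hence $\bar G>c_1k$ in $c_2Q$. We now fix $k$ so small that $c_2Q\supset Q_{R+2}$. This also fixes $D$ and $L$.

\emph{Step 3: perturbation.} Both $G$ and $\bar G$ have energy at most $2^N\Lambda\theta$. Subtracting their equations and testing with $G-\bar G$, we get
\[
\sum_i\int_D\big(|\partial_iG|+|\partial_i\bar G|\big)^{p_i-2}|\partial_i(G-\bar G)|^2dx\le C\e .
\]
By the H\"older and Poincar\'e inequalities, $\|G-\bar G\|_{L^1(D)}\to0$ as $\e\to0$, uniformly in the coefficients. Let $h=c_1k/2$ and $z\in Q_R$. Then $z+Q_{2h}\subset c_2Q$, so
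\[
|\{v<h\}\cap(z+Q_{2h})|\le h^{-1}\|G-\bar G\|_{L^1(D)}\le\nu_o|Q_h|
\]
if $\e$ is small. Lemma \ref{DG} gives $v\ge h/2$ in $z+Q_h$.
\end{proof}

\begin{remark}\label{range}
If $q>p_*$, Lemma \ref{expansion} fails. This is the vanishing phenomenon found by V\'etois \cite{Vet}, and it can be seen as follows. Let $G\in\Wo(\R^N)$ solve $-\LL G=\mathbf 1_{Q_1}$. It is bounded, and $|\{G>k\}|\le Ck^{1-p_*}$ as in \eqref{weak}. This measure is at most $\nu_o|Q(k,\rho)|$ when $\rho=Ck^{1-p_*/q}$ with $C$ large. Suppose that $G\le2k$ in $\{x_N>b\}$, where $b\ge1$. Lemma \ref{DG}, applied to $2k-G$, gives $G\le3k/2$ in $\{x_N>b+2\rho\}$. On iteration the radii $\rho$ are summable, so $G$ vanishes in a half-space.
\end{remark}

\section{Geometric Setting and Auxiliary Results}\label{s4}

\subsection{The intrinsic boxes}
In \eqref{delta} the left side of the inequality is nonincreasing in $k$, and the right side is increasing. So the inequality holds for $k<\delta_\nu(\rho)$ and fails for $k>\delta_\nu(\rho)$. Lowering $k$ or raising $\rho$ enlarges the box, and therefore
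\begin{equation}\label{P1}
\delta_{t\nu}\ge t^{1/\kappa}\delta_\nu\quad(0<t\le1),\qquad\delta_{t\nu}\le t^{1/\kappa}\delta_\nu\quad(t\ge1).
\end{equation}
For the same reason $\rho^{\ell/\kappa}\delta_\nu(\rho)$ is nondecreasing in $\rho$. Hence, for $\sigma\in(0,1)$ and with constants depending also on $\sigma$,
\begin{equation}\label{P2}
c\,\delta_\nu(\sigma\rho)\le\int_{\sigma\rho}^\rho\delta_\nu(r)\frac{dr}r\le C\,\delta_\nu(\rho).
\end{equation}
A cut-off function between $Q(k,\rho)$ and its double shows that
\begin{equation}\label{capbox}
\C\big(\overline{Q(k,\rho)}\big)\le Ck^{1-p_1}\,k^\kappa\rho^\ell\qquad\text{for }k\ge1 .
\end{equation}
In particular $\delta\le C_1$, where $C_1$ depends only on the data.

Finally, let $L\ge1$, $\sigma=1/(8L)$, and let $n\ge1$ be an integer. Then
\begin{equation}\label{nest}
k'\ge4^{-n}k\quad\Longrightarrow\quad2L\,Q(k',\sigma^n\rho)\subset Q(k,\rho).
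\end{equation}
Indeed, the ratio of the $i$-th sides of $Q(k',\sigma^n\rho)$ and $Q(k,\rho)$ is
\[
(k'/k)^{1-q/p_i}\sigma^{nq/p_i}\le(4\sigma)^{nq/p_i}\le1/(2L).
\]

\subsection{From mass to positivity}

\begin{proposition}\label{positivity}
There are $L\ge3$ and $c_o,\e_o\in(0,1)$, depending only on the data, with the following property. Let $Q=Q(k,\rho)$, and let the coefficients have small oscillation in $LQ$. If $v\ge0$ is a supersolution in $LQ$ with measure $\mu$, then
\[
\mu(\overline Q)\ge k^\kappa\rho^\ell\quad\Longrightarrow\quad v\ge c_ok\ \text{ in }Q .
\]
\end{proposition}

\begin{proof}
By \eqref{scale} we may take $k=1$ and $Q=Q_1$. Let $\nu$ be the restriction of $\mu$ to $\overline{Q_1}$, normalized to have mass one. Then $\nu\le\mu$, so $v$ lies above the function $G$ of Lemma \ref{spread}. The function $w=\min\{G,c_1\}$ satisfies $\int_{Q_2}|\nabla w|\le C$ and $|\{w=c_1\}|\ge c_1$.

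We use the clustering argument of \cite{DGVc}. Divide $Q_2$ into $n^N$ cubes of half-side $2h$, where $h=1/n$. Call a cube \emph{rich} if $\{w=c_1\}$ fills at least the fraction $c_14^{-N}/2$ of it. At least $c\,n^N$ cubes are rich. If $|\{w<c_1/2\}|>\nu_o|Q_h|$ inside a rich cube, Poincar\'e's inequality shows that the integral of $|\nabla w|$ over this cube is at least $c\,h^{N-1}$. If this happened in every rich cube, we would get $\int_{Q_2}|\nabla w|\ge c/h$. That is false for some $h\le c_1/2$ depending only on the data.

For this $h$ there is therefore a cube $z+Q_{2h}\subset Q_2$ in which $|\{v<h\}|\le\nu_o|Q_h|$. By Lemma \ref{DG}, $v\ge h/2$ in $z+Q_h$. Now apply Lemma \ref{expansion} to $(2/h)\,v(z+hy/2)$ with $R=6/h$. It gives a lower bound for $v$ on $z+Q_3$, which contains $Q_1$.
\end{proof}

\subsection{Capacity estimates}
Let $D$ be open, $F\subset D$ compact, and $0<\lambda\le1$. Let $\mathcal K$ be the closure in $\Wo(D)$ of the Lipschitz functions $\phi$ with compact support in $D$ and $\phi\ge\lambda$ on $F$. The \emph{potential of $F$ in $D$ at height $\lambda$} is the minimizer $G$ of $\sum_i\int a_i|\partial_i\phi|^{p_i}/p_i$ over the convex set $\mathcal K$. It satisfies
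\begin{equation}\label{VI}
\int\A(\nabla G)\cdot\nabla(\phi-G)\,dx\ge0\qquad\text{for all }\phi\in\mathcal K .
\end{equation}
By truncation, $0\le G\le\lambda$, and $G=\lambda$ a.e. on $F$. By \eqref{VI}, $G$ is a supersolution whose measure $\mu_G$ is supported in $F$.

\begin{lemma}\label{caplemma}
We have $\mu_G(F)\ge\Lambda^{-1}\lambda^{q-1}\C(F)$. If $D=\R^N$, then also $\mu_G(K)\le C\,\C(K\cap F)$ for every compact set $K$.
\end{lemma}

\begin{proof}
Since $E(\lambda\xi)\ge\lambda^qE(\xi)$,
\[
\lambda^q\C(F)\le\int E(\nabla G)\le\Lambda\langle\mu_G,G\rangle\le\Lambda\lambda\,\mu_G(F).
\]
For the second claim, let $\phi$ be admissible for $\C(K\cap F)$. We may assume $0\le\phi\le1$. As $1\le2-G\le2$, Young's inequality gives
\[
\mu_G(K)\le\langle\mu_G,(2-G)\phi^q\rangle\le-\frac1\Lambda\int\phi^qE(\nabla G)+C\sum_i\int\phi^{q-1}|\partial_iG|^{p_i-1}|\partial_i\phi|\le C\int E(\nabla\phi).\qedhere
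\]
\end{proof}

\section{Proof of the main results}\label{s5}

We begin with the rule that selects the radii. Let $d_0>0$ and $d_j\ge0$ for $j\ge1$. Put $j_0=0$, and let $j_{n+1}$ be the least $j>j_n$ such that
\begin{equation}\label{select}
d_j\ge2^{j_n-j}d_{j_n}.
\end{equation}
The process stops if there is no such $j$. The selected terms are positive, and the terms skipped after $j_n$ add up to at most $d_{j_n}$. Hence, for every $J\ge0$,
\begin{equation}\label{retain}
\sum_{n\ge1,\ j_n\le J}d_{j_n}\ge\frac12\sum_{j=0}^Jd_j-d_0 .
\end{equation}

\subsection{Proof of Theorem \ref{wolff}}
Testing with $u_-$ shows that $u\ge0$.

\emph{The lower bound.} Take $L$ from Proposition \ref{positivity}, and put $\sigma=1/(8L)$ and $\rho_j=\sigma^jR$, where $R>0$. Let $d_0>0$ be arbitrary, and let $d_j=\delta_\mu(\rho_j)/2$ for $j\ge1$. Select $j_n$ by \eqref{select}, and set $Q^n=Q(d_{j_n},\rho_{j_n})$ and $b_n=\inf_{Q^n}u$.

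By \eqref{nest}, $LQ^n\subset Q^{n-1}$. Proposition \ref{positivity}, applied to $u-b_{n-1}$, gives $b_n\ge b_{n-1}+c_od_{j_n}$. Since $u(x_o)\ge b_n$ for all $n$, it follows from \eqref{retain} and \eqref{P2} that
\[
u(x_o)\ge c\int_0^{\sigma R}\delta_\mu(\rho)\frac{d\rho}\rho-c_od_0 .
\]
Now let $d_0\to0$ and $R\to\infty$.

\emph{The upper bound.} Let $\theta>0$, and let $\e\in(0,1)$ be a number to be fixed in terms of the data. Put $\rho_j=8^{-j}R$ and
\[
k_0=\max\{\theta,\,2\e^{-1/\kappa}\delta_\mu(\rho_0)\},\qquad k_{j+1}=\max\{k_j/2,\,2\e^{-1/\kappa}\delta_\mu(\rho_{j+1})\}.
\]
Let $Q^j=Q(k_j,\rho_j)$, $b_0=0$ and $b_{j+1}=b_j+k_j$. By \eqref{nest}, $2Q^{j+1}\subset Q^j$. By \eqref{P1}, $\mu(\overline{Q^j})\le\e k_j^\kappa\rho_j^\ell$. Define
\[
X_j=\frac1{k_j^s|Q^j|}\int_{Q^j}(u-b_j)_+^s\,dx .
\]
We have $k_j^s|Q^j|=2^Nk_j^{s+N-qS}\rho_j^{qS}$, and the exponent $s+N-qS=s-(q-1)+\kappa$ is positive. Hence $k_j^s|Q^j|\le Ck_{j+1}^s|Q^{j+1}|$, even when $k_{j+1}$ is much larger than $k_j$. Lemma \ref{KMlemma}, applied to $u-b_j$ after the scaling \eqref{scale}, therefore gives
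\[
X_{j+1}\le C(X_j+\e)^\chi .
\]
As $\chi>1$, we can fix $\e$ so that $X_j\le\e$ implies $X_{j+1}\le\e$.

Since $u\in L^{p^*}(\R^N)$ and $s<p^*$, H\"older's inequality gives
\[
X_0^{p^*/s}\le\frac{\|u\|_{p^*}^{p^*}}{k_0^{p^*}|Q^0|}\le\frac{\|u\|_{p^*}^{p^*}}{\theta^{p^*+N-qS}R^{qS}} .
\]
So for large $R$ we have $X_j\le\e<1$ for all $j$. Each $Q^j$ then contains a set of positive measure on which $u\le b_j+k_j$. These boxes shrink to $x_o$, so by \eqref{P2}
\[
u(x_o)\le\sum_{j\ge0}k_j\le2\theta+C\sum_{j\ge0}\delta_\mu(\rho_j)\le2\theta+C\int_0^\infty\delta_\mu(\rho)\frac{d\rho}\rho .
\]
Let $\theta\to0$. This argument used no assumption on the oscillation of the coefficients. \qed

\subsection{Proof of Theorem \ref{modulus}}
Fix $b>\max_{\partial\Omega\cap\overline Q}f$. Let $w=(u-b)_+$ in $\Omega\cap Q$ and $w=0$ in $Q\setminus\Omega$. Then $0\le w\le\omega$. Since $w\le(u-f)_++(f-b)_+$ in $\Omega \cap Q$, we have $\eta w\in\Wo(\Omega)$ for all $\eta\in C_o^\infty(Q)$. Testing with $\eta\min\{w/\e,1\}$, where $\eta\ge0$, and letting $\e\to0$ shows that $-w$ is a supersolution in $Q$.

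\emph{The chain of boxes.} Take $L$ and $c_o$ from Proposition \ref{positivity}, and put $\sigma=1/(8L)$ and $\rho_j=\sigma^jR$. Fix $c_3>0$ such that
\[
c_3<\Lambda^{-1/\kappa},\qquad c_3C_1\le1-2^{-1/\beta}.
\]
Let $d_0=1/c_3$ and $d_j=\delta(\rho_j)$ for $j\ge1$, and select $j_n$ by \eqref{select}. Set $\lambda_0=k_0=1$, and for $n\ge1$
\[
k_n=c_3\lambda_{n-1}^\beta d_{j_n},\qquad\lambda_n=\lambda_{n-1}-\frac{c_ok_n}\omega .
\]
Because $\delta\le C_1$, we have $k_n\le1$ and $2^{-1/\beta}\lambda_{n-1}\le\lambda_n\le\lambda_{n-1}$. Together with \eqref{select}, this gives $k_n\ge4^{j_{n-1}-j_n}k_{n-1}$. By \eqref{nest}, the boxes $Q^n=Q(k_n,\rho_{j_n})$ satisfy $2LQ^n\subset Q^{n-1}$.

\emph{The iteration.} We claim that
\begin{equation}\label{claim}
w\le\omega\lambda_n\quad\text{in }Q^n .
\end{equation}
This is true for $n=0$. Assume it for $n-1$, and write $\lambda=\lambda_{n-1}$, $D=LQ^n$ and $F=\overline{Q^n}\setminus\Omega$. Then $v=\omega\lambda-w$ is a nonnegative supersolution in $Q^{n-1}$, and $D\Subset Q^{n-1}$. Let $G$ be the potential of $F$ in $D$ at height $\lambda$.

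On $D$, the function $w$ is the limit in $\W(D)$ of functions $w_m\in C_o^\infty(\Omega)$. The Lipschitz functions $(\omega\lambda-w_m)_+$ converge to $v$ and are at least $\lambda$ on $F$. It follows that $\min\{G,v\}\in\mathcal K$. By \eqref{VI},
\[
\int\A(\nabla G)\cdot\nabla(G-v)_+\le0\le\int\A(\nabla v)\cdot\nabla(G-v)_+ ,
\]
so $G\le v$ by \eqref{comp}.

Next, $k_n<(\Lambda^{-1}\lambda^{q-1})^{1/\kappa}\delta(\rho_{j_n})$ by the choice of $c_3$. So Lemma \ref{caplemma} and \eqref{P1} give
\[
\mu_G(\overline{Q^n})\ge\Lambda^{-1}\lambda^{q-1}\C(F)\ge k_n^\kappa\rho_{j_n}^\ell .
\]
By Proposition \ref{positivity}, $v\ge G\ge c_ok_n$ in $Q^n$. This proves \eqref{claim}.

\emph{Conclusion.} Given $\rho<R$, choose $J$ with $\rho_{J+1}<\rho\le\rho_J$. Let $n$ be the last index with $j_n\le J$. Then $Q(1,\rho)\subset Q^n$, because $k_n\le1$. Write $I=\int_\rho^R\delta(r)\,dr/r$. By \eqref{retain}, \eqref{P2} and $d_0\ge\delta(R)$,
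\[
\int_{\lambda_n}^1t^{-\beta}dt\ge\sum_{m=1}^n\frac{\lambda_{m-1}-\lambda_m}{\lambda_{m-1}^\beta}=\frac{c_oc_3}\omega\sum_{m=1}^nd_{j_m}\ge\frac{cI}\omega-1 .
\]
The function $\Phi$ is the inverse of $\lambda\mapsto\int_\lambda^1t^{-\beta}dt$, and $|(\log\Phi)'|\le1$. Hence $\lambda_n\le3\Phi(cI/\omega)$. Letting $b$ decrease to $\max_{\partial\Omega\cap\overline Q}f$ gives the upper bound for $u-f(x_o)$. The lower bound follows by applying this to $-u$. \qed

\subsection{Proof of Theorem \ref{main}}
We take for $\e_o$ the smaller of the constants that Proposition \ref{positivity} gives for the exponents $(p_1,\dots,p_N)$ and for $(p_1,\dots,p_N,q)$. The second system also satisfies \eqref{H}: in $N+1$ variables $\kappa$ is unchanged, and $\ell$ becomes $\ell+1$.

\emph{(iii) implies (i).} Solutions of \eqref{D} are bounded, by comparison with constants. In Theorem \ref{modulus}, let first $\rho\to0$ and then $R\to0$.

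\emph{(iii) implies (ii).} We use a barrier of the type found in \cite{KL,BBGP}. Let $u$ solve \eqref{CD} and let $\e>0$. Choose $A$ so large that $At_o^2\ge2\sup_{\Omega_T}|f|$ and
\[
f(x,t)\le f(x_o,t_o)+\e+A|x-x_o|^2+A(t-t_o)^2\quad\text{on }\overline{\Omega_T}.
\]
Let $V$ solve $-\LL V=2AT$ in $\Omega$, with $V-A|x-x_o|^2\in\Wo(\Omega)$. It is nonnegative, and it is bounded by Lemma \ref{bounded}. The function
\[
f(x_o,t_o)+\e+V(x)+A(t-t_o)^2
\]
is a supersolution of \eqref{eq} that dominates the initial and lateral data. So it dominates $u$. A symmetric bound holds from below, and it remains to prove that $V\to0$ at $x_o$.

Add a variable $z$ with exponent $q$ and coefficient $1$, and define $b>0$ by $(bq')^{q-1}=2AT$. Then $U(x,z)=V(x)+b|z|^{q'}$ solves the homogeneous equation in $\Omega\times(-1,1)$. It takes the datum $A|x-x_o|^2+b|z|^{q'}$ on $\partial\Omega\times(-1,1)$. The intrinsic boxes at $(x_o,0)$ are $Q(k,\rho)\times(-\rho,\rho)$. By Fubini's theorem, the capacity of $F\times[-\rho,\rho]$ in $\R^{N+1}$ is at least $2\rho\,\C(F)$. So the Wiener integrand of $\Omega\times(-1,1)$ at $(x_o,0)$ is at least $\delta(\rho)$. Theorem \ref{modulus}, in $N+1$ variables, gives $U\to0$ at $(x_o,0)$, as required.

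\emph{Each of (i) and (ii) implies (iii).} Here the coefficients are only measurable. Suppose that the integral in (iii) converges. Let $G$ be the potential of $F=\overline{B_R(x_o)}\setminus\Omega$ in $\R^N$ at height $1$. By Lemma \ref{caplemma} and \eqref{P1},
\[
\delta_{\mu_G}(\rho)\le C\min\big\{\delta(\rho),\ (\C(F)\rho^{-\ell})^{1/\kappa}\big\}.
\]
By \eqref{capbox}, $\C(F)\to0$ as $R\to0$. Dominated convergence and the upper bound of Theorem \ref{wolff} show that $G(x_o)<1/2$ for some small $R$. Since $G=1$ a.e. on $F$, every neighborhood of $x_o$ contains a subset of $\Omega$ of positive measure on which $G<1/2$.

Let $f$ be Lipschitz and supported in $B_R(x_o)$, with $0\le f\le1$ and $f(x_o)=1$. Every nonnegative function in the class that defines $\mathcal K$ dominates $f$ outside $\Omega$. Hence $(f-G)_+\in\Wo(\Omega)$. Also $G$ is a nonnegative solution in $\Omega$. By comparison, $G$ dominates the solution of \eqref{D} with datum $f$. It also dominates the solution of \eqref{CD} with datum $f(x)\min\{t/t_o,1\}$. Neither of them can tend to $1$ at the point in question, so (i) and (ii) both fail. \qed

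\subsection{Proof of Corollary \ref{cusp}}
We first record a density test, valid under \eqref{H}. By \eqref{sob}, $\C(K)\ge c|K|^{1/\chi}$, and $qS/\chi=\ell$. With \eqref{P1} this gives, for $0<\theta\le1$,
\begin{equation}\label{density}
|Q(1,\rho)\setminus\Omega|\ge\theta|Q(1,\rho)|\quad\Longrightarrow\quad\delta(\rho)\ge c(\theta)>0 .
\end{equation}
For the exponents of the corollary, put $n=N-1$. Then $\ell=q/p+n-q$ and $\kappa=q-q/p$ are positive, so \eqref{H} holds.

Let $\alpha\ge q/p$. Near the origin the complement contains $\{x_1\le-A|y|^{q/p}\}$, which has the same positive density in all the boxes $Q(1,\rho)$. So (iii) holds by \eqref{density}.

Let $\alpha<q/p$. We only use that near the origin the complement lies in $\{A|y|^\alpha\le|x_1|\}$. Take $k=\rho^\e$ with $\e>0$ small. For small $\rho$, the set $\overline{Q(k,\rho)}\setminus\Omega$ lies in the cylinder $\{|x_1|\le r,\ |y|\le h\}$, where
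\[
r=\rho^{q/p-\e(q/p-1)},\qquad h=(r/A)^{1/\alpha}.
\]
A product cut-off function bounds the capacity of this cylinder by
\[
C(r^{1-p}h^n+rh^{n-q})\le C(A,\alpha)\,r^{1+(n-q)/\alpha},
\]
where we used $q/\alpha>p$. Since $n>q$ and $\alpha<q/p$, we have $\frac qp\big(1+\frac{n-q}\alpha\big)>\ell$. So for small $\e$ the capacity is less than $k^\kappa\rho^\ell$ for all small $\rho$. Thus $\delta(\rho)\le\rho^\e$, and (iii) fails.

Cones correspond to $\alpha=1$. After a translation, the complement of the annulus near $(\pm1,0)$ lies in $\{|y|^2/2\le|x_1|\}$, which is the case $\alpha=2$. \qed

\section{Appendix: measurable coefficients}

We prove Theorem \ref{rough}. We first find an explicit function and a divergence-free field of the right sizes. We then correct both by small pyramids, as in \cite{Cel}, until each component of the field has the sign of the corresponding derivative. For linear equations, coefficients are built from differential inclusions in \cite{AFS}.

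\begin{lemma}\label{algebra}
Let $\xi,\eta\in\R^N$ with $\xi\cdot\eta>0$. There are a skew-symmetric matrix $B$ and a finite set $\mathcal Z\subset\R^N$, whose convex hull contains the origin in its interior, such that
\[
(\xi+\zeta)_i\,(\eta+B\zeta)_i>0\qquad\text{for all }\zeta\in\mathcal Z\text{ and all }i .
\]
\end{lemma}

\begin{proof}
The vectors $g$ with $\sum_ig_i=0$ and $g_i>-\xi_i\eta_i$ for all $i$ form a nonempty open subset of a hyperplane. Choose one with $g_i\notin\{0,\xi_i\eta_i\}$ for all $i$. We claim that there are $\xi_i',\eta_i'$ with
\[
\xi_i'\eta_i'=g_i,\qquad(\xi_i+\xi_i')(\eta_i+\eta_i')>0,\qquad(\xi_i-\xi_i')(\eta_i-\eta_i')>0 .
\]
There are three cases.
\begin{itemize}
\item If $g_i=-t^2\xi_i\eta_i$ with $t>0$, take $\xi_i'=t\xi_i$ and $\eta_i'=-t\eta_i$. Both products equal $\xi_i\eta_i+g_i>0$.
\item If $g_i=t^2\xi_i\eta_i$ with $t>0$, then $\xi_i\eta_i>0$ and $t\ne1$. Take $\xi_i'=t\xi_i$ and $\eta_i'=t\eta_i$.
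\item If $\xi_i=0$, then $g_i>0$ and the products are $g_i\pm\xi_i'\eta_i$. Take $\xi_i'\ne0$ small and $\eta_i'=g_i/\xi_i'$. The case $\eta_i=0$ is symmetric.
\end{itemize}
Now $\xi'\ne0$ and $\xi'\cdot\eta'=0$. So $B=(\eta'\otimes\xi'-\xi'\otimes\eta')/|\xi'|^2$ is skew-symmetric and $B\xi'=\eta'$. Take $\mathcal Z=\{\pm\xi'\pm\e e_i:1\le i\le N\}$ with $\e$ small.
\end{proof}

\subsection{The model}
Put $p=p_1$. Write $x=(x',y)$, where $x'$ collects the variables with exponent $p$ and $y$ collects the others. Let
\[
\Omega=\Big\{x\in B_1:\ \sum_j|y_j|^{p_j}<|x'|^p\Big\},\qquad\Omega'=\Omega\cap\{y\ne0\}.
\]
The set $\{\sum_j|y_j|^{p_j}\ge|x'|^p\}$ is invariant under the dilations $x_i\mapsto t^{1/p_i}x_i$. So it has the same positive density in all the boxes $Q(1,\rho)$. Under \eqref{H}, condition (iii) follows from \eqref{density}.

For $x'\ne0$ and $y\ne0$, define $v>0$ by
\[
\sum_j|y_j|^{p_j}v^{p-p_j}=|x'|^p .
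\]
The left side decreases in $v$ from $\infty$ to $0$. So $v$ is well defined and of class $C^1$, and it extends continuously by $0$ to $\{y=0,\ x'\ne0\}$. Within $B_1$, the set $\Omega$ is $\{v<1\}$.

Put $H=(v/|x'|)^p$. The defining equation reads $\sum_j|y_j/v|^{p_j}=|x'/v|^p=H^{-1}$. Hence $|x_i|\le vH^{-1/p_i}$ for all $i$, and implicit differentiation gives $|\partial_iv|\le CH^{1/p_i}$.

Let $Z=(x_i/p_i)_i$ and $\psi=H/v=v^{p-1}|x'|^{-p}$. The two scalings of the defining equation give
\[
x\cdot\nabla v=v,\qquad Z\cdot\nabla v=0,\qquad x\cdot\nabla\psi=Z\cdot\nabla\psi=-\psi .
\]
Therefore the field $\mathbf F=\psi\,(x-p_*Z)$ satisfies, in $\Omega'$,
\[
\dive\mathbf F=\big(N-1-p_*(S-1)\big)\psi=0,\qquad\mathbf F\cdot\nabla v=H,\qquad|\mathbf F_i|\le CH^{1/p_i'} .
\]
The function $\psi$ is locally bounded in $\Omega$, so the $y$-components of $\mathbf F$ are locally $O(|y|)$. A cut-off in $|y|$ then shows that $\dive\mathbf F=0$ in all of $\Omega$. Since $S>1$,
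\[
\int_\Omega H\,dx\le\int_\Omega|x'|^{-p}dx\le C\int_0^1r^{pS-p-1}dr<\infty .
\]
Extend $w=(1-v)_+$ by zero to $\{x'=0\}$. It is bounded, locally Lipschitz away from the origin, and has finite energy in $B_1$. Take $\vartheta\in C_o^\infty(B_1)$ equal to $1$ near the origin. The origin has zero capacity by \eqref{capbox}, so $\vartheta w\in\Wo(\Omega)$. The function $f=1-(1-\vartheta)w$ is Lipschitz on bounded sets, $f(0)=1$, and $v-f=-\vartheta w\in\Wo(\Omega)$.

\subsection{The correction}
For $x\in\Omega'$, the pair $\xi_i=H^{-1/p_i}\partial_iv$, $\eta_i=H^{-1/p_i'}\mathbf F_i$ lies in a fixed compact subset of $\{\xi\cdot\eta=1\}$. The inequalities of Lemma \ref{algebra} are open conditions. So finitely many systems $(B,\mathcal Z)$ serve a neighborhood of this compact set, with all the factors bounded above and away from zero in absolute value.

Fix $\hat x\in\Omega'$ and the system that serves it, and let $h=H(\hat x)$. Put $\hat\zeta_i=h^{1/p_i}\zeta_i$ and $\hat B_{ij}=h^{1-1/p_i-1/p_j}B_{ij}$. The matrix $\hat B$ is again skew-symmetric. For $0<t\le1/4$ consider the pyramid
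\[
\phi(x)=\Big(t+\min_{\zeta\in\mathcal Z}\hat\zeta\cdot(x-\hat x)\Big)_+ .
\]
It satisfies $0\le\phi\le t$, and its support $P$ is a compact polytope that shrinks homothetically to $\hat x$ as $t\to0$. For small $t$ we have $P\subset\Omega'$. Moreover, almost everywhere in $P$ the numbers
\[
\partial_i(v+\phi)\qquad\text{and}\qquad(\mathbf F+\hat B\nabla\phi)_i
\]
have the same sign, and their absolute values are comparable to $H^{1/p_i}$ and $H^{1/p_i'}$ respectively. The constants depend only on the exponents.

The eccentricities of these polytopes are locally bounded in $\Omega'$. By Vitali's theorem, a disjoint sequence $P_m$ of them covers almost all of $\Omega'$. Put
\[
u=v+\sum_m\phi_m,\qquad\tilde{\mathbf F}=\mathbf F+\sum_m\hat B_m\nabla\phi_m .
\]
Since $H\in L^1(\Omega)$, the first series converges in $\Wo(\Omega)$ and the second in $L^1(\Omega)$. Each $\hat B_m\nabla\phi_m$ is divergence free, because $\hat B_m$ is skew-symmetric. So $\dive\tilde{\mathbf F}=0$ in $\Omega$.

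Define $a_i=\tilde{\mathbf F}_i/(|\partial_iu|^{p_i-2}\partial_iu)$ a.e. in $\Omega$, and $a_i=1$ elsewhere. These coefficients are bounded above and away from zero, and $u$ solves \eqref{D} with the datum $f$. On the open set $\{v<1/4\}\cap\Omega$, which accumulates at the origin, we have $u\le1/2$. As $f(0)=1$, the origin is irregular. \qed

\begin{thebibliography}{99}
\bibitem{AFS} K. Astala, D. Faraco, L. Sz\'ekelyhidi Jr., \emph{Convex integration and the $L^p$ theory of elliptic equations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 7 (2008), 1--50.
\bibitem{AP} B. Avelin, M. Parviainen, \emph{Wiener's criterion and resolutivity for the $p$-parabolic equation}, arXiv:2610.26466.
\bibitem{BBGP} A. Bj\"orn, J. Bj\"orn, U. Gianazza, M. Parviainen, \emph{Boundary regularity for degenerate and singular parabolic equations}, Calc. Var. Partial Differential Equations 52 (2015), 797--827.
\bibitem{BB} P. Bousquet, L. Brasco, \emph{Lipschitz regularity for orthotropic functionals with nonstandard growth conditions}, Rev. Mat. Iberoam. 36 (2020), 1989--2032.
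\bibitem{BK} S.-S. Byun, H. Kim, \emph{Harnack inequality for anisotropic fully nonlinear equations with nonstandard growth}, arXiv:2604.07783.
\bibitem{Cel} A. Cellina, \emph{On minima of a functional of the gradient: sufficient conditions}, Nonlinear Anal. 20 (1993), 343--347.
\bibitem{CHS} S. Ciani, E. Henriques, I. I. Skrypnik, \emph{Fine boundary continuity for degenerate double-phase diffusion}, arXiv preprint, March 2024.
\bibitem{CMV} S. Ciani, S. Mosconi, V. Vespri, \emph{Parabolic Harnack estimates for anisotropic slow diffusion}, arXiv:2012.09685.
\bibitem{CV} F. C. C\^{\i}rstea, J. V\'etois, \emph{Fundamental solutions for anisotropic elliptic equations: existence and a priori estimates}, Comm. Partial Differential Equations 40 (2015), 727--765.
\bibitem{DGVc} E. DiBenedetto, U. Gianazza, V. Vespri, \emph{Local clustering of the non-zero set of functions in $W^{1,1}(E)$}, Rend. Lincei Mat. Appl. 17 (2006), 223--225.
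\bibitem{DGV} E. DiBenedetto, U. Gianazza, V. Vespri, \emph{Remarks on local boundedness and local H\"older continuity of local weak solutions to anisotropic $p$-Laplacian type equations}, arXiv:1610.09509.
\bibitem{FVV} F. Feo, J. L. V\'azquez, B. Volzone, \emph{Anisotropic $p$-Laplacian evolution of fast diffusion type}, Adv. Nonlinear Stud. 21 (2021), 523--555.
\bibitem{GZ} R. Gariepy, W. P. Ziemer, \emph{A regularity condition at the boundary for solutions of quasilinear elliptic equations}, Arch. Rational Mech. Anal. 67 (1977), 25--39.
\bibitem{GLL} U. Gianazza, N. Liao, T. Lukkari, \emph{A boundary estimate for singular parabolic diffusion equations}, arXiv:1703.04907.
\bibitem{Gia} M. Giaquinta, \emph{Growth conditions and regularity, a counterexample}, Manuscripta Math. 59 (1987), 245--248.
\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen, O. Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Dover, 2006.
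\bibitem{KL} T. Kilpel\"ainen, P. Lindqvist, \emph{On the Dirichlet boundary value problem for a degenerate parabolic equation}, SIAM J. Math. Anal. 27 (1996), 661--683.
\bibitem{KM} T. Kilpel\"ainen, J. Mal\'y, \emph{The Wiener test and potential estimates for quasilinear elliptic equations}, Acta Math. 172 (1994), 137--161.
\bibitem{Lions} J.-L. Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, 1969.
\bibitem{LSS} V. Liskevich, I. I. Skrypnik, Z. Sobol, \emph{Estimates of solutions for the parabolic $p$-Laplacian equation with measure via parabolic nonlinear potentials}, Commun. Pure Appl. Anal. 12 (2013), 1731--1744.
\bibitem{LSW} W. Littman, G. Stampacchia, H. F. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa 17 (1963), 43--77.
\bibitem{Maz} V. G. Maz'ya, \emph{On the continuity at a boundary point of solutions of quasi-linear elliptic equations}, Vestnik Leningrad. Univ. 25 (1970), 42--55.
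\bibitem{Tro} M. Troisi, \emph{Teoremi di inclusione per spazi di Sobolev non isotropi}, Ricerche Mat. 18 (1969), 3--24.
\bibitem{Vet} J. V\'etois, \emph{Decay estimates and a vanishing phenomenon for the solutions of critical anisotropic equations}, Adv. Math. 284 (2015), 122--158.
\bibitem{Wie} N. Wiener, \emph{The Dirichlet problem}, J. Math. Phys. 3 (1924), 127--146.
\end{thebibliography}

\end{document}
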